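\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}

\title{Gram matrices of integer frames for irrational quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a nonsingular irrational quadratic form in $n$ variables, we count the $k$-tuples of integer vectors of size $T$ whose Gram matrix lies in a prescribed window of bounded size. We obtain an asymptotic formula with an explicit error term, for definite and indefinite forms alike, when $n \ge 2k+3$, and we show that the formula can fail when $n = 2k+2$. This extends the quantitative Oppenheim theorem and G\"otze's solution of the Davenport--Lewis conjecture from vectors to frames. The main new ingredient is a sharp mean value estimate for the Siegel theta sum of an arbitrary nonsingular real form.
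\end{abstract}

\maketitle

\section{Introduction}

The distribution of the values of a real quadratic form at integer points is one of the classical problems shared by number theory and dynamics. Call a form \emph{irrational} if it is not proportional to a form with integer coefficients. Margulis \cite{Mar87} proved the Oppenheim conjecture on the values of indefinite irrational forms, and Eskin, Margulis and Mozes \cite{EMM} found the asymptotic number of values in an interval for forms of signature $(p,q)$ with $p \ge 3$, $q \ge 1$. For positive definite irrational forms in $n \ge 5$ variables, Davenport and Lewis \cite{DL72} conjectured that the gaps between the values tend to zero. This was proved by Bentkus and G\"otze \cite{BG99} for $n \ge 9$ and by G\"otze \cite{Go04} in full. Buterus, G\"otze, Hille and Margulis \cite{BGHM} later gave an effective treatment of both problems for $n \ge 5$.

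In the theory of integral forms, one represents forms as well as numbers. If $A$ is a symmetric $n \times n$ matrix and $X$ is an $n \times k$ matrix, then $A[X] = X^{\mathsf t}AX$ is the Gram matrix of the columns of $X$, and the problem is to solve $A[X] = B$. The classical results hold for $n \ge 2k+3$. In this range, Raghavan \cite{Ra59} obtained an asymptotic formula when $A$ is positive definite and the eigenvalues of $B$ are large and comparable, and Hsia, Kitaoka and Kneser \cite{HKK} proved a local-global principle. Their proofs use Siegel modular forms and $p$-adic lattices, respectively, and neither tool is available for irrational $A$.

Here we solve the counting problem for irrational forms in the same range of dimensions. Throughout, $A$ is a nonsingular real symmetric $n \times n$ matrix, $\cS$ is the space of real symmetric $k \times k$ matrices with the measure $\mathrm dB = \prod_{i \le j} \mathrm db_{ij}$, and $|\cdot|$ is the Euclidean norm. Given $w \in C_c^\infty(\R^{n \times k})$ and $f \in C_c^\infty(\cS)$, we study
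\begin{equation}\label{eq1.1}
\cN_T(B) = \sum_{X \in \Z^{n \times k}} w(X/T) f(A[X] - B).
\end{equation}
Let $\sigma_w$ be the density of the image of the measure $w(X)\dd X$ under $X \mapsto A[X]$. It is continuous when $n \ge 2k+3$ (see \eqref{eq5.1}). It is also continuous when $w$ is supported on matrices of rank $k$, since the map is a submersion there. We measure the irrationality of $A$ by
\[ H_A(T) = \min\Big\{ T, \ \inf_{\lambda, M} \big( |M| + T^2|\lambda A - M| \big) \Big\}, \]
where $\lambda$ runs over $\R$ and $M$ over the nonzero integer $n \times n$ matrices. Clearly, $H_A(T) \to \infty$ as $T \to \infty$ if and only if $A$ is irrational.

\begin{theorem}\label{thm1}
Let $n \ge 2k+3$ and $0 < \delta < \frac12 - \frac{k+1}n$. Then, for all $T \ge 1$ and $B \in \cS$,
\[ \cN_T(B) = T^{k(n-k-1)} \Big( \sigma_w(T^{-2}B) \int_{\cS} f + O\big( \|f\|_* \, H_A(T)^{-\delta} \big) \Big). \]
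Here $\|f\|_*$ is the norm defined in \eqref{eq3.2}, and the implied constant depends only on $A$, $w$ and $\delta$.
\end{theorem}

In the next statement, $\mathcal J \subset \cS$ is any bounded Jordan measurable set of positive volume, and $\Gamma_k$ is the multivariate gamma function.

\begin{cor}
Let $n \ge 2k+3$ and let $A$ be irrational.
\begin{itemize}
\item[(i)] If $A$ has signature $(p,q)$ with $p,q \ge k$, then there is $c_{A,k} > 0$ such that, as $T \to \infty$,
\[ \#\{ X \in \Z^{n \times k} : |X| \le T, \ A[X] \in \mathcal J \} \sim c_{A,k} \vol(\mathcal J)\, T^{k(n-k-1)}. \]
\item[(ii)] If $A$ is positive definite and $\mathcal K \subset \cS$ is a compact set of positive definite matrices, then, uniformly in $B \in T^2\mathcal K$ as $T \to \infty$,
\[ \#\{ X \in \Z^{n \times k} : A[X] \in B + \mathcal J \} \sim \frac{\pi^{nk/2} (\det B)^{(n-k-1)/2}}{\Gamma_k(n/2) (\det A)^{k/2}} \vol(\mathcal J). \]
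\item[(iii)] Suppose that $|\lambda A - M| \gtrsim |M|^{-\mu}$ for some $\mu > 0$ and all $\lambda, M$ as above. Then there is $\eta = \eta(n,k,\mu) > 0$ with the following property. If $\mathcal K$ is a compact subset of $\{ A[X] : X \in \R^{n \times k}, \ \operatorname{rank} X = k \}$, $T$ is large, and $B \in T^2\mathcal K$, then some $X \in \Z^{n \times k}$ of rank $k$ satisfies $|X| \lesssim T$ and $|A[X] - B| < T^{-\eta}$.
\end{itemize}
\end{cor}

Part (ii) has a simple geometric meaning. Take a lattice in $\R^n$, $n \ge 2k+3$, that is not similar to an integral lattice, and a nondegenerate $k$-simplex $\Sigma$. Then for \emph{every} large real $T$, the lattice contains a simplex whose edge lengths agree with those of $T\Sigma$ to within $o(1/T)$. By Liouville's theorem, part (iii) applies whenever two entries of $A$ have an irrational algebraic ratio.

The condition $n \ge 2k+3$ in Theorem \ref{thm1} is best possible. In fact, when $B = 0$, we can say exactly which signatures admit an asymptotic formula of this shape.

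\begin{theorem}\label{thm2}
Let $p \ge q \ge k$ and $n = p+q \ge 3$. The formula
\begin{equation}\label{eq1.2}
\cN_T(0) = T^{k(n-k-1)} \Big( \sigma_w(0) \int_{\cS} f + o(1) \Big)
\end{equation}
holds for all irrational $A$ of signature $(p,q)$, all $f$, and all $w$ supported on matrices of rank $k$, if and only if $p \ge k+2$.
\end{theorem}

When $k = 1$, results of this kind are contained in \cite{BGHM, EMM, Go04}. For $k \ge 2$ and indefinite $A$, the density of the Gram matrices was established by Dani and Margulis \cite{DM89} and by Borel and Prasad \cite{BP92}. Gorodnik and Weiss \cite{GW07} obtained an asymptotic formula for bases of $\Z^n$, and Ghosh, Gorodnik and Nevo \cite{GGN} found the rate of density in that problem for almost all ternary forms. One can also regard $A[X]$ as a system of $r = \frac12 k(k+1)$ quadratic forms. M\"uller \cite{Mu08} treats systems in which every nonzero form in the real pencil is irrational and has rank greater than $8r$. Our pencil contains forms of rank $n$, so his theorem requires $n > 4k(k+1)$, and any condition that asks for rank proportional to $r$ requires $n \gtrsim k^2$.

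To reach a bound that is linear in $k$, we prove a mean value estimate for the theta sum
\[ S_T(\alpha) = \sum_{X \in \Z^{n \times k}} w(X/T)\, e(\tr \alpha A[X]) \qquad (\alpha \in \cS), \]
where $e(x) = e^{2\pi ix}$. The estimate has the order of magnitude of the contribution from $|\alpha| \lesssim T^{-2}$, and it needs no arithmetic hypothesis on $A$.

\begin{theorem}[Mean value estimate]\label{thm3}
For all $n,k \ge 1$, $s > 2(k+1)/n$ and $T \ge 1$, one has
\[ \int_{|\alpha| \le 1} |S_T(\alpha)|^s \dd\alpha \lesssim T^{snk - k(k+1)}. \]
\end{theorem}

Following \cite{BGHM, Go04}, we bound $S_T(\alpha)$ by the height of a lattice and estimate moments of that height by the method of \cite{EMM}. Kim and Yeon \cite{KY26} have recently used such moments for systems of quadratic forms. The argument in \cite{BGHM} relies on spherical functions of $\mathrm{SL}_2(\R)$, whereas our group is $\mathrm{Sp}_{2k}(\R)$, and we replace it with two observations. First, although $S_T$ does not factor over the rows of $X$, the volume of any single sublattice is bounded below by a product over the rows (Lemma \ref{l4}). This gives the critical moment up to a factor $T^\eps$. Second, that factor can be removed by applying the resulting estimates again at two much smaller scales (Proposition \ref{p1}).

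The paper is organized as follows. Section \ref{s2} collects lemmas on exponential sums and lattices. In Section \ref{s3}, we deduce Theorems \ref{thm1} and \ref{thm3} from three propositions, which are proved in Sections \ref{s4} and \ref{s5}. We prove Theorem \ref{thm2} in Section \ref{s6} and the corollary in Section \ref{s7}. Section \ref{s8} lists some questions that we leave open.

\section{Background material}
\label{s2}

From now on, we write
\[ N = nk, \qquad D = k(k+1), \qquad \beta = (k+1)/n, \]
so that $\dim \cS = D/2$ and $N\beta = D$. Implied constants may depend on $A$, $w$ and fixed exponents such as $\eps$ and $\delta$. We write $X \cdot Y = \tr X^{\mathsf t}Y$, and $\|\cdot\|$ is the operator norm. We begin with the integral
\[ I(\gamma) = \int_{\R^{n \times k}} w(X)\, e(\tr \gamma A[X]) \dd X. \]

\begin{lemma}\label{l1}
If $n \ge 2k+3$, then $(1 + |\gamma|)I(\gamma)$ is integrable over $\cS$.
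\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq2.1}
\tr \gamma A[X+Z] - \tr \gamma A[X] = X \cdot (2AZ\gamma) + \tr \gamma A[Z].
\end{equation}
Let $\lambda_1, \dots, \lambda_k$ be the eigenvalues of $\gamma$. Squaring and integrating first over $X$, we get
\[ |I(\gamma)|^2 \lesssim \int_{|Z| \lesssim 1} (1 + |Z\gamma|)^{-2N} \dd Z \lesssim \prod_{j=1}^k (1 + |\lambda_j|)^{-n}. \]
Under $\mathrm d\gamma$, the eigenvalues have density proportional to $\prod_{i<j} |\lambda_i - \lambda_j| \le \prod_j (1 + |\lambda_j|)^{k-1}$. Since $1 + |\gamma| \le \prod_j (1 + |\lambda_j|)$ and $k - n/2 < -1$, the lemma follows.
\end{proof}

Let $\Lambda$ be a lattice in a Euclidean space $V$ of dimension $\ell$. For a subgroup $\Delta \subseteq \Lambda$, let $\cov(\Delta)$ be its covolume in its span, with $\cov(\{0\}) = 1$. The \emph{height} of $\Lambda$ is
\[ h(\Lambda) = \max_{\Delta \subseteq \Lambda} \cov(\Delta)^{-1}. \]
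If $\mu_1, \dots, \mu_\ell$ are the successive minima of $\Lambda$, then reduction theory gives $h(\Lambda) \asymp \prod_i \max(1, \mu_i^{-1})$, while the ball of radius $\rho$ about $0$ contains $\asymp \prod_i \max(1, \rho\mu_i^{-1})$ points of $\Lambda$. Hence,
\begin{equation}\label{eq2.2}
h(\Lambda) \asymp \#\{ v \in \Lambda : |v| \le 1 \} \asymp \sum_{v \in \Lambda} (1 + |v|)^{-\ell-1}.
\end{equation}
Our main example is $V = \R^{n \times k} \oplus \R^{n \times k}$, with the maps
\begin{equation}\label{eq2.3}
a_T(X,Y) = (T^{-1}X, TY), \qquad u_\alpha(X,Y) = (X, Y + X\alpha) \quad (\alpha \in \cS).
\end{equation}
We set
\[ \Lambda_A = \Z^{n \times k} \oplus (2A)^{-1}\Z^{n \times k}, \qquad h_T(\alpha) = h(a_Tu_\alpha\Lambda_A). \]

\begin{lemma}\label{l2}
For $T \ge 1$ and $\alpha \in \cS$, one has $|S_T(\alpha)|^2 \lesssim T^Nh_T(\alpha)$ and $h_T(\alpha) \lesssim T^N$.
\end{lemma}

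\begin{proof}
By \eqref{eq2.1} and Poisson summation over $X$,
\[ |S_T(\alpha)|^2 \lesssim T^N \sum_{|Z| \lesssim T} \sum_{M} (1 + T|2AZ\alpha + M|)^{-2N-1}, \]
where $Z, M \in \Z^{n \times k}$. The first bound follows from \eqref{eq2.2}. So does the second, because if $(X,Y) \in \Lambda_A$ and $|a_Tu_\alpha(X,Y)| \le 1$, then there are $O(T^N)$ choices for $X$ and, given $X$, $O(1)$ choices for $Y$.
\end{proof}

Next, we study how such maps distort volumes. Consider two models, each consisting of a Euclidean space $E$, a nondegenerate bilinear form $b$ given by an orthogonal matrix, and isometries $a_T$ and $u \in U$ of $b$.
\begin{itemize}
\item[(S)] $E = \R^k \oplus \R^k$, $b((x,y),(x',y')) = x \cdot y' - y \cdot x'$, and $a_T$ and $U = \{ u_\alpha : \alpha \in \cS \}$ are given by \eqref{eq2.3} with $n = 1$.
\item[(O)] $E = \R^k \oplus \R^{n-2k} \oplus \R^k$, and $b$ is the symmetric form with $b(v,v) = 2x \cdot z + y \cdot Jy$ for $v = (x,y,z)$. Here $J$ is diagonal with entries $\pm 1$, and $b$ has signature $(p,q)$, $p \ge q \ge k$. We put $a_T(x,y,z) = (T^{-1}x, y, Tz)$, and $U$ consists of the maps
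\[ (x,y,z) \mapsto \big( x, \ y + \xi x, \ z - \xi^{\mathsf t}Jy + (\zeta - \tfrac12 \xi^{\mathsf t}J\xi)x \big), \]
with $\xi \in \R^{(n-2k) \times k}$ and $\zeta \in \R^{k \times k}$ skew-symmetric.
\end{itemize}
Model (O) is needed only in Section \ref{s6}. We write $\mathrm du$ for Haar measure on $U$. A \emph{decomposable} element of an exterior algebra is a nonzero wedge product $v$ of vectors, and $|v|$ is the volume they span.

\begin{lemma}\label{l3}
Let $s = k+1$ in model {\rm (S)} and $s = p-1$ in model {\rm (O)}. For every decomposable $v \in \bigwedge E$ and every compact $\fB \subset U$,
\[ \sup_{T \ge 1} \int_{\fB} |a_Tuv|^{-s} \dd u < \infty. \]
\end{lemma}

\begin{proof}
Let $G$ be the isometry group of $b$, $W$ the subspace defined by $v$, and $W_0$ the radical of $b|_W$. Write $v = v_0 \wedge e_1 \wedge \dots \wedge e_r$, where $v_0$ defines $W_0$. For $g \in G$, let $e_i'$ be the component of $ge_i$ perpendicular to $gW_0$. Then $b(e_i', e_j') = b(e_i, e_j)$, and so
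\[ 0 < |\det(b(e_i,e_j))| \le |e_1' \wedge \dots \wedge e_r'|^2 = |gv|^2/|gv_0|^2. \]
Thus, we may assume that $W$ is totally isotropic, of dimension $j \ge 1$, and that $|v| = 1$.

The compact group $\mathsf K = G \cap \mathrm O(E)$ is $\mathrm U(k)$ or $\mathrm O(p) \times \mathrm O(q)$, and it acts transitively on the manifold of isotropic $j$-planes. We compute the Jacobian of $g$ at $W$ with respect to the $\mathsf K$-invariant measure. After multiplying by an element of $\mathsf K$, we may assume that $gW = W$, so that $|\det (g|_W)| = |gv|$. The tangent space at $W$ contains $\operatorname{Hom}(W, W^b/W)$, where $W^b$ is the $b$-orthogonal complement. The quotient is $\operatorname{Sym}^2 W^*$ in model (S) and $\bigwedge^2 W^*$ in model (O). As $g$ has determinant $\pm1$ on $W^b/W$, the Jacobian is $|gv|^{-s_j}$, where
\[ s_j = 2k+1-j \ \text{ in model (S)}, \qquad s_j = n-1-j \ \text{ in model (O)}. \]
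The Jacobian integrates to $1$. Also, $s_j \ge s$, because $j \le k$ in (S) and $j \le q$ in (O). By H\"older's inequality,
\begin{equation}\label{eq2.4}
\int_{\mathsf K} |a_T\kappa v|^{-s} \dd\kappa \le 1.
\end{equation}

Let $E^-$ be the $x$-space. The map $u \mapsto u^{-1}E^-$ is a diffeomorphism from $U$ onto the open set of isotropic $k$-planes that are graphs over $E^-$. In this chart, the $\mathsf K$-invariant measure has a positive continuous density. If $\kappa^{-1}E^- = u^{-1}E^-$ with $u \in \fB$, then $g = \kappa u^{-1}$ is a bounded element of $G$ that preserves $E^-$ and $(E^-)^b$. Hence, $a_Tg^{\pm1}a_T^{-1}$ is bounded for $T \ge 1$, and $|a_T\kappa v| \asymp |a_Tuv|$. The lemma follows from \eqref{eq2.4}.
\end{proof}

\begin{lemma}\label{l4}
Let $V = \R^{n \times k} \oplus \R^{n \times k}$. For every decomposable $v \in \bigwedge V$ and every compact $\fB \subset \cS$,
\[ \sup_{T \ge 1} \int_{\fB} |a_Tu_\alpha v|^{-\beta} \dd\alpha < \infty. \]
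\end{lemma}

\begin{proof}
Splitting $(X,Y)$ into rows gives an orthogonal decomposition $V = E_1 \oplus \dots \oplus E_n$, and $g = a_Tu_\alpha$ acts on each $E_l$ as in model (S). Let $F_l = E_1 \oplus \dots \oplus E_l$, and let $W$ be the subspace defined by $v$. Choose a basis of $W$ with wedge product $v$ in $n$ stages, at stage $l$ extending a basis of $W \cap F_{l-1}$ to one of $W \cap F_l$. The projections to $E_l$ of the vectors added at stage $l$ are linearly independent. Let $v_l$ be their wedge product, with $v_l = 1$ if there are none.

After applying $g$, the volume of the vectors from stage $l$ modulo the earlier vectors is at least their volume modulo $F_{l-1}$, which is $|gv_l|$. Therefore,
\[ |gv| \ge |gv_1| \cdots |gv_n|. \]
Since $n\beta = k+1$, the claim follows from H\"older's inequality and Lemma \ref{l3}.
\end{proof}

The bounds in Lemmas \ref{l3} and \ref{l4} depend on $v$. The next lemma makes them uniform and passes from vectors to lattices. The first step is a compactness argument familiar from subadditive ergodic theory (cf.\ \cite{SS00}). The second is the method of \cite{EMM}, in the form used for random walks in \cite{BQ12, EM04}. The lemma applies to \eqref{eq2.3} and to model (O). We use only that $a_T$ and $U$ lie in $\mathrm{SL}(V)$, that the one-parameter group $a_T$ normalizes $U$, and that $\|a_T^{-1}ua_T - \mathrm{Id}\| \lesssim T^{-1}$ for $T \ge 1$ and $u$ in a compact set.

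\begin{lemma}\label{l5}
Let $s > 0$ and $\ell = \dim V$. Suppose that $\int_{\fB} |a_Tuv|^{-s} \dd u$ is bounded in $T \ge 1$ for each compact $\fB \subset U$ and each decomposable $v$ of degree $1, \dots, \ell - 1$. Fix a compact $\fB$ and $\eps > 0$. Then, uniformly in such $v$, in lattices $\Lambda$ and in $T \ge 1$,
\begin{equation}\label{eq2.5}
\int_{\fB} |a_Tuv|^{-s} \dd u \lesssim T^\eps |v|^{-s}, \qquad \int_{\fB} h(a_Tu\Lambda)^s \dd u \lesssim T^\eps h(\Lambda)^s.
\end{equation}
If all the integrals in the hypothesis tend to $0$ as $T \to \infty$, then \eqref{eq2.5} holds with $\eps = 0$.
\end{lemma}

\begin{proof}
Let $\fB'$ be a compact neighborhood of $\fB$, and let $u_1, u_2, \dots$ be independent and uniformly distributed on $\fB'$. For a large fixed $t$, put
\[ g_m = a_tu_m \cdots a_tu_1 = a_{t^m}z_mu_1, \qquad z_m = (a_t^{1-m}u_ma_t^{m-1}) \cdots (a_t^{-1}u_2a_t). \]
Here $z_m$ is independent of $u_1$, and $\|z_m - \mathrm{Id}\| \lesssim t^{-1}$. We choose $t$ so that always $z_m^{-1}\fB \subseteq \fB'$. Then there is a compact $\fB''$ such that, for all $m \ge 1$ and all functions $F \ge 0$,
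\begin{equation}\label{eq2.6}
\int_{\fB} F(a_{t^m}u) \dd u \lesssim \E F(g_m) \lesssim \int_{\fB''} F(a_{t^m}u) \dd u.
\end{equation}

Let $\mathcal V$ be the compact set of decomposable unit vectors of degree $1, \dots, \ell-1$. The functions $\phi_m(v) = \E|g_mv|^{-s}$ are continuous on $\mathcal V$; let $\Phi_m$ be their maxima. Put $\theta = t^\eps$. By \eqref{eq2.6} and the hypothesis, each $v \in \mathcal V$ has an $m(v) \ge 1$ with $\phi_{m(v)}(v) < \theta^{m(v)}$. By compactness, we may take $m(v) \le m_0$ for all $v$. Under the stronger hypothesis, we can arrange that $\phi_{m(v)}(v) < \frac12$ with $m(v) \le m_0$, and we then put $\theta = 2^{-1/m_0}$ instead. For $m > m_0$, conditioning on the first $m(v)$ steps gives $\phi_m(v) \le \theta^{m(v)}\Phi_{m - m(v)}$. By induction,
\begin{equation}\label{eq2.7}
\Phi_m \lesssim \theta^m.
\end{equation}
Changing $T$ by a bounded factor changes the integrals in \eqref{eq2.5} by a bounded factor, so \eqref{eq2.6} and \eqref{eq2.7} give the first bound in \eqref{eq2.5}.

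Now fix $m$, and choose $\Omega \ge 1$ so that $g_m^{\pm1}$ always have norm at most $\Omega$ on $\bigwedge V$. Fix $0 < \eta < \Omega^{-2}$. For $\Delta \subseteq \Lambda$ of rank $i$, put $\psi(\Delta) = \eta^{i(\ell-i)}/\cov(\Delta)$, and let $\tilde h(\Lambda) = \max_\Delta \psi(\Delta)$, so that $\tilde h \asymp h$. Call a primitive subgroup $\Delta$ \emph{relevant} if $\psi(\Delta) \ge \Omega^{-2}\tilde h(\Lambda)$. The maximum defining $\tilde h(g_m\Lambda)$ is always attained at the image of a relevant subgroup.

There is at most one relevant subgroup of each rank. Indeed, if $\Delta \ne \Delta'$ are relevant of rank $i$, then $\Delta \cap \Delta'$ and $\Delta + \Delta'$ have ranks $i - j$ and $i + j$, with $j \ge 1$. The standard inequality $\cov(\Delta \cap \Delta')\cov(\Delta + \Delta') \le \cov(\Delta)\cov(\Delta')$ (see \cite[\S5]{EMM}) then gives the contradiction
\[ \tilde h(\Lambda)^2 \ge \psi(\Delta \cap \Delta')\psi(\Delta + \Delta') \ge \eta^{-2j^2}\psi(\Delta)\psi(\Delta') > \tilde h(\Lambda)^2. \]
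It follows that
\[ \E\,\tilde h(g_m\Lambda)^s \le \ell\,\Phi_m \tilde h(\Lambda)^s + 1 + \cov(\Lambda)^{-s}. \]
The quantity $1 + \cov(\Lambda)^{-s}$ is $\mathrm{SL}(V)$-invariant and at most $2h(\Lambda)^s$. By \eqref{eq2.7}, we may choose $m$ with $\ell\Phi_m \le t^{2\eps m}$, or with $\ell\Phi_m \le \frac12$ under the stronger hypothesis. Iterating $r$ times, we bound $\E\,\tilde h(g_{mr}\Lambda)^s$ by $O(r\,t^{2\eps mr}h(\Lambda)^s)$ and $O(h(\Lambda)^s)$, respectively. Together with \eqref{eq2.6}, this completes the proof, after renaming $\eps$.
\end{proof}

For $L \ge 1$, the ball $|\alpha| \le L$ is covered by $O(L^{D/2})$ unit balls, whose centers $\alpha_0$ satisfy $h(u_{\alpha_0}\Lambda_A) \lesssim L^{2N}$. Lemmas \ref{l4} and \ref{l5} therefore yield
\begin{equation}\label{eq2.8}
\int_{|\alpha| \le L} h_T(\alpha)^\beta \dd\alpha \lesssim L^{3D}T^\eps \qquad (L, T \ge 1).
\end{equation}

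\section{Proofs of Theorems \ref{thm1} and \ref{thm3}}
\label{s3}

Let $c_k = 2^{k(k-1)/2}$ and $\hat f(\alpha) = c_k\int_{\cS} f(B)e(-\tr \alpha B) \dd B$. By Fourier inversion,
\begin{equation}\label{eq3.1}
\cN_T(B) = \int_{\cS} \hat f(\alpha) S_T(\alpha) e(-\tr \alpha B) \dd\alpha.
\end{equation}
The norm in Theorem \ref{thm1} is
\begin{equation}\label{eq3.2}
\|f\|_* = \sup_{\alpha \in \cS}\, (1 + |\alpha|)^{3D+2} \big( |\hat f(\alpha)| + |\nabla \hat f(\alpha)| \big).
\end{equation}
As in the Davenport--Heilbronn method, there is a single major arc,
\[ \mathfrak M = \{ \alpha \in \cS : |\alpha| \le c/T \}, \qquad \mathfrak m = \cS \setminus \mathfrak M, \]
where $c = c(A,w) > 0$ is a small constant fixed in Section \ref{s5}. The following two propositions, which hold for all $n$ and $k$, are proved in Section \ref{s4}.

\begin{prop}\label{p1}
For $K, L, T \ge 1$ and any fixed $\eps > 0$,
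\[ \vol\{ \alpha \in \cS : |\alpha| \le L, \ h_T(\alpha) \ge T^N/K \} \lesssim L^{3D}T^{-D}K^{\beta+\eps}. \]
\end{prop}

\begin{prop}\label{p2}
If $L, T \ge 1$, $\alpha \in \mathfrak m$ and $|\alpha| \le L$, then $h_T(\alpha) \lesssim LT^N/H_A(T)$.
\end{prop}

The third proposition is proved in Section \ref{s5}.

\begin{prop}\label{p3}
If $n \ge 2k+3$, the contribution of $\mathfrak M$ to \eqref{eq3.1} is
\[ T^{N-D} \Big( \sigma_w(T^{-2}B) \int_{\cS} f + O(\|f\|_*T^{-1}) \Big). \]
\end{prop}

Let $s > 2\beta$ and $K_0 \ge 1$, and let $\mathfrak X$ be a measurable subset of $\{|\alpha| \le L\}$ on which $h_T(\alpha) \lesssim T^N/K_0$. We split $\mathfrak X$ dyadically according to the size of $h_T$. For small $\eps$, Lemma \ref{l2} and Proposition \ref{p1} give
\begin{equation}\label{eq3.3}
\int_{\mathfrak X} |S_T(\alpha)|^s \dd\alpha \lesssim L^{3D}T^{sN-D} \sum_{j \ge 0} (2^jK_0)^{\beta - s/2 + \eps} \lesssim L^{3D}T^{sN-D}K_0^{\beta - s/2 + \eps}.
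\end{equation}
By Lemma \ref{l2}, the choice $K_0 = 1$ is always allowed, and this proves Theorem \ref{thm3}.

Now let $n \ge 2k+3$, so that $2\beta < 1$. By Proposition \ref{p2}, we may apply \eqref{eq3.3} with $s = 1$, $\mathfrak X = \mathfrak m \cap \{ |\alpha| \le L \}$ and $K_0 = \max(1, H_A(T)/L)$. We obtain
\[ \int_{\mathfrak X} |S_T(\alpha)| \dd\alpha \lesssim L^{3D+1}T^{N-D}H_A(T)^{-\delta}. \]
Summing over dyadic $L$ and using \eqref{eq3.2}, we see that $\mathfrak m$ contributes $O(\|f\|_*T^{N-D}H_A(T)^{-\delta})$ to \eqref{eq3.1}. Since $H_A(T) \le T$ and $N - D = k(n-k-1)$, Theorem \ref{thm1} follows from Proposition~\ref{p3}. \qed

\section{Minor arc analysis}
\label{s4}

We first show that very large heights come from rational approximations. Let $R$ be a linear endomorphism of $\R^{n \times k}$ with rational matrix. Let $\mathcal L_R$ be the group of $X \in \Z^{n \times k}$ with $R(X) \in \Z^{n \times k}$, and let $q_R$ be its index in $\Z^{n \times k}$. Note that $q_RR$ has an integer matrix. For $\alpha \in \cS$, let $\hat\alpha$ denote the map $X \mapsto X\alpha$, and put
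\[ F_R(\alpha) = \hat\alpha - (2A)^{-1}R. \]
For an endomorphism $F$ of $\R^{n \times k}$, we write $\cD(F) = \det(\mathrm{Id} + F^*F)^{1/2}$, so that
\[ \max(1, \|F\|) \le \cD(F) \le (1 + \|F\|)^N. \]
The subgroup $\Delta_R = \{ (X, -(2A)^{-1}R(X)) : X \in \mathcal L_R \}$ of $\Lambda_A$ satisfies
\begin{equation}\label{eq4.1}
\cov(a_Tu_\alpha\Delta_R) = T^{-N}q_R\,\cD(T^2F_R(\alpha)).
\end{equation}
Below, $C_0$ denotes a sufficiently large constant.

\begin{lemma}\label{l6}
If $K \ge 1$, $T \ge C_0K$ and $h_T(\alpha) \ge T^N/K$, then $q_R\,\cD(T^2F_R(\alpha)) \le K$ for some $R$.
\end{lemma}

\begin{proof}
Choose $\Delta \subseteq \Lambda_A$ with $\cov(a_Tu_\alpha\Delta) \le KT^{-N}$. Let $r$ and $l$ be the ranks of the image and the kernel of the projection $(X,Y) \mapsto X$ on $\Delta$. The covolume of $a_Tu_\alpha\Delta$ is at least the product of the covolumes of its image and kernel under this projection, and so it is $\gtrsim T^{l-r}$. As $r \le N$ and $T \ge C_0K$, this forces $r = N$ and $l = 0$. Thus, $\Delta$ has finite index in some $\Delta_R$, and we apply \eqref{eq4.1}.
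\end{proof}

\subsection*{Proof of Proposition \ref{p1}}

If $T \le C_0K^2$, the claim follows from \eqref{eq2.8} and Chebyshev's inequality, because $N\beta = D$. Suppose that $T > C_0K^2$. By Lemma \ref{l6}, the set in question is covered by the sets
\[ \mathfrak E_R = \{ \alpha \in \cS : |\alpha| \le L, \ \cD(T^2F_R(\alpha)) \le K/q_R \}. \]
Let $\mathcal R$ be the set of $R$ with $\mathfrak E_R \ne \varnothing$, and pick $\alpha_R \in \mathfrak E_R$ for each $R \in \mathcal R$. It suffices to prove that
\begin{equation}\label{eq4.2}
\vol(\mathfrak E_R) \lesssim T^{-D}(K/q_R)^{\beta+\eps} \qquad \text{and} \qquad \sum_{R \in \mathcal R} q_R^{-\beta} \lesssim L^{3D}K^\eps.
\end{equation}

For the first bound, put $t = (K/q_R)^{1/2} \ge 1$ and $F = T^2F_R(\alpha_R)$, so that $\|F\| \le t^2$. Write $\alpha = \alpha_R + t^2T^{-2}\gamma$. Then $T^2F_R(\alpha) = F + t^2\hat\gamma$. Hence, $\alpha \in \mathfrak E_R$ implies that $\|\gamma\| \le 2$ and $\cD(F + t^2\hat\gamma) \le t^2$. Let $v$ be the wedge product of the vectors $(X, t^{-2}F(X))$, as $X$ runs over an orthonormal basis of $\R^{n \times k}$. Then
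\[ |v| \ge 1, \qquad |a_tu_\gamma v| = t^{-N}\cD(F + t^2\hat\gamma). \]
By Lemma \ref{l4} and the first inequality in \eqref{eq2.5}, applied at scale $t$,
\[ \vol(\mathfrak E_R) \le T^{-D}t^{D + 2\beta} \int_{\|\gamma\| \le 2} \cD(F + t^2\hat\gamma)^{-\beta} \dd\gamma = T^{-D}t^{2\beta} \int_{\|\gamma\| \le 2} |a_tu_\gamma v|^{-\beta} \dd\gamma \lesssim T^{-D}t^{2\beta+\eps}. \]

For the second bound, let $R \ne R'$ belong to $\mathcal R$. The matrix of $q_Rq_{R'}(R - R')$ is integral and nonzero, and $q_R, q_{R'} \le K$, so $\|R - R'\| \ge K^{-2}$. On the other hand,
\[ \|F_R(\alpha_R)\|, \ \|F_{R'}(\alpha_{R'})\| \le KT^{-2} \le C_0^{-2}K^{-3}. \]
Hence, $|\alpha_R - \alpha_{R'}| > 2c_1K^{-2}$ for some constant $0 < c_1 \le 1$, and the balls $|\alpha - \alpha_R| \le c_1K^{-2}$ are disjoint. Each has volume $\asymp K^{-D}$. On the ball about $\alpha_R$, we have $K^2\|F_R(\alpha)\| \le 2$, so \eqref{eq4.1} at scale $K$ gives $h_K(\alpha) \gtrsim K^N/q_R$. Using \eqref{eq2.8} at scale $K$, we conclude that
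\[ \sum_{R \in \mathcal R} q_R^{-\beta} = \sum_{R \in \mathcal R} K^{-D}(K^N/q_R)^\beta \lesssim \int_{|\alpha| \le L+1} h_K(\alpha)^\beta \dd\alpha \lesssim L^{3D}K^\eps. \]
This establishes \eqref{eq4.2}. \qed

\subsection*{Proof of Proposition \ref{p2}}

Put $K = \max(1, T^N/h_T(\alpha))$. By Lemma \ref{l2}, $h_T(\alpha) \asymp T^N/K$, so we must show that $H_A(T) \lesssim KL$. This is clear if $T < C_0K$. Otherwise, Lemma \ref{l6} gives an $R$ with $q_R \le K$ and $q_R\|F_R(\alpha)\| \le KT^{-2}$. Hence, the matrix of the map $X \mapsto 2q_RAX\alpha$ is within $O(KT^{-2})$ of the integer matrix of $q_RR$. The former consists of the $n \times n$ blocks $2q_R\alpha_{ij}A$.

Choose $i,j$ with $|\alpha_{ij}| \ge |\alpha|/k$, and put $\lambda = 2q_R\alpha_{ij}$. Then $T^{-1} \lesssim |\lambda| \lesssim KL$, and $|\lambda A - M| \lesssim KT^{-2}$ for an integer matrix $M$. If $M$ were zero, we would have $T \lesssim K$, which is impossible when $C_0$ is large. Therefore,
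\[ H_A(T) \le |M| + T^2|\lambda A - M| \lesssim KL, \]
as required. \qed

\section{The major arc}
\label{s5}

We now prove Proposition \ref{p3}. Poisson summation gives
\[ S_T(\alpha) = T^N \sum_{M \in \Z^{n \times k}} \int_{\R^{n \times k}} w(X)\, e(T^2\tr \alpha A[X] - TM \cdot X) \dd X. \]
Fix $c$ so small that $|2TAX\alpha| \le \frac12$ whenever $\alpha \in \mathfrak M$ and $X$ lies in the support of $w$. When $M \ne 0$, the phase is then $T|M|$ times a quadratic polynomial with bounded coefficients whose gradient has length at least $\frac12$ on that support. Integration by parts bounds the integral by $O((T|M|)^{-N-1})$. Hence,
\[ S_T(\alpha) = T^NI(T^2\alpha) + O(1) \qquad (\alpha \in \mathfrak M). \]
The error term contributes $O(\|f\|_*)$ to \eqref{eq3.1}, which is acceptable because $N - D \ge 1$. The main term contributes
\[ T^{N-D} \int_{|\gamma| \le cT} \hat f(T^{-2}\gamma) I(\gamma) e(-T^{-2}\tr \gamma B) \dd\gamma. \]
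By Lemma \ref{l1}, replacing $\hat f(T^{-2}\gamma)$ by $\hat f(0) = c_k\int f$ and extending the integration to $\cS$ changes the integral by $O(\|f\|_*T^{-1})$. Finally, $I$ is the Fourier transform of the image of $w(X)\dd X$ under $X \mapsto A[X]$. Since $I$ is integrable, that image has the continuous density
\begin{equation}\label{eq5.1}
\sigma_w(Y) = c_k\int_{\cS} I(\gamma)e(-\tr \gamma Y) \dd\gamma,
\end{equation}
and the proposition follows. \qed

\section{The admissible signatures: Proof of Theorem \ref{thm2}}
\label{s6}

\subsection{The case $p \le k+1$}

Here $p - q$ is $0$ or $1$. Consider the form
\[ \sqrt2\,x_1y_1 + x_2y_2 + \dots + x_qy_q, \]
with an additional term $z^2$ if $p = q+1$. It has signature $(p,q)$, and it is irrational because $n \ge 3$. It vanishes on the $x$-space, a rational subspace of dimension $q \ge \max(k, n-k-1)$. Let $w \ge 0$ be supported on matrices of rank $k$ and positive at some matrix with columns in that subspace. For all $f \ge 0$ with $f(0) = 1$ and all large $T$, we have $\cN_T(0) \ge c_wT^{qk} \ge c_wT^{N-D}$, where $c_w > 0$ is independent of $f$. This contradicts \eqref{eq1.2} when $\int f$ is small. In particular, the signature $(k+1,k+1)$ shows that Theorem \ref{thm1} fails for $n = 2k+2$.

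\subsection{The case $p \ge k+2$}

Theorem \ref{thm1} covers every such signature except $(k+2,k)$. The following ineffective argument, modeled on \cite{EMM}, covers all of them.

We use model (O) and write $A_0$ for the matrix of $b$. The group $G^\circ = \mathrm{SO}(A_0)^\circ$ has a simple Lie algebra, since $p \ge 3$ and $q \ge 1$. After rescaling $A$ and $f$ and making a linear change of variables, we may replace $A$ by $A_0$ and $\Z^{n \times k}$ by $\Lambda^k$, where $\Lambda$ is a unimodular lattice on which $A_0$ is irrational. Let $\mathrm d\Lambda'$ be the invariant probability measure on the space of unimodular lattices. We use three published results.
\begin{itemize}
\item[(a)] The orbit $G^\circ\Lambda$ is dense. This is a standard consequence of Ratner's theorem \cite{Ra91}; see \cite{BP92}.
\item[(b)] Since $G^\circ\Lambda$ is dense and $U$ is the expanding horospherical subgroup of $a_2$ in $G^\circ$, Shah's theorem \cite[Theorem 1.4]{Sh96} gives, for $\nu \in C_c(U)$ and bounded continuous $\Psi$,
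\[ \lim_{T \to \infty} \int_U \nu(u)\Psi(a_Tu\Lambda) \dd u = \int_U \nu \int \Psi(\Lambda') \dd\Lambda'. \]
(Convergence along $T = 2^m$ implies convergence along all $T$, by uniform continuity of compactly supported test functions.)
\item[(c)] If $F \in C_c(\R^{n \times k})$ is supported on matrices of rank $k < n$, then $\tilde F(\Lambda') = \sum_{X \in \Lambda'^k} F(X)$ has mean value $\int F$ (Rogers \cite{Ro55}).
\end{itemize}

Let $v$ be decomposable of degree $1, \dots, n-1$. We claim that $|a_Tuv| \to \infty$ for almost all $u$. The component of $uv$ that is expanded by $a_T$ is a polynomial in $u$, so otherwise it vanishes identically. Let $P$ be the stabilizer of $E^-$ in $G^\circ$. It preserves the sum of the non-expanded eigenspaces, and $PU$ is open in $G^\circ$. By analyticity, $a_T$ expands no vector in the span of $G^\circ v$. As $G^\circ$ acts on this span with determinant $1$, the group $a_T$ acts trivially on it. By simplicity, so does $G^\circ$, which contradicts the irreducibility of $E$. This proves the claim.

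Fix $s$ with $k < s < p-1$. By the claim and Lemma \ref{l3}, the stronger hypothesis of Lemma \ref{l5} holds for this $s$. Hence, $\int_{\fB} h(a_Tu\Lambda)^s \dd u$ is bounded in $T$. For $F$ as in (c), the function $\tilde F$ is continuous, and $\tilde F \lesssim h^k$ by \eqref{eq2.2}. Thus, (b) and (c) give, by uniform integrability,
\begin{equation}\label{eq6.1}
\lim_{T \to \infty} \sum_{X \in \Lambda^k} \int_U \nu(u)F(a_TuX) \dd u = \int_U \nu \int F.
\end{equation}
If the sum over $X$ is replaced by an integral, the two sides are equal for every $T$.

It remains to choose $F$. Write $X = (x,y,z)$ in blocks, with $x$ of size $k \times k$, and let $\mathcal O = \{ X : \det x \ne 0 \}$. For $X \in \mathcal O$, there is a unique $u(X) \in U$ such that $u(X)X = (x,0,z')$ with $x^{\mathsf t}z'$ symmetric. The map $X \mapsto (x, u(X), A_0[X])$ is a homeomorphism from $\mathcal O$ onto $\mathrm{GL}_k(\R) \times U \times \cS$, and
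\[ u(X/T) = u(X), \qquad u(a_Tu'X) = a_Tu(X)u'^{-1}a_T^{-1} \quad (u' \in U). \]
We may assume that $f \ge 0$. Take $F(X) = \varphi(x)\chi(u(X))f(A_0[X])$, with $\varphi \in C_c(\mathrm{GL}_k(\R))$, $\chi \in C_c(U)$, $\chi \ge 0$ and $\int \chi = 1$. Conjugation by $a_T$ multiplies $\xi$ by $T$ and $\zeta$ by $T^2$, so it multiplies $\mathrm du$ by $T^{k(n-2k) + k(k-1)} = T^{N-D}$. Therefore,
\begin{equation}\label{eq6.2}
\int_U \nu(u)F(a_TuX) \dd u = T^{D-N}\varphi(x/T)\,\nu_T(u(X))\,f(A_0[X]),
\end{equation}
where the functions $\nu_T$ have a common compact support and converge uniformly to $\nu$.

Let $m_T$ be the measure on $\mathrm{GL}_k(\R) \times U$ that places mass $T^{D-N}f(A_0[X])$ at $(x/T, u(X))$ for each $X \in \Lambda^k \cap \mathcal O$. Let $m_T'$ be its analogue with the sum over $X$ replaced by an integral. By \eqref{eq6.1} and \eqref{eq6.2}, $m_T(\varphi \otimes \nu_T)$ and $m_T'(\varphi \otimes \nu_T)$ have the same finite limit. Taking $\varphi, \nu \ge 0$ equal to $1$ on large compact sets, we see that both families of measures are locally bounded as $T \to \infty$. Hence, $m_T - m_T'$ tends to $0$ on products $\varphi \otimes \nu$, and so on all compactly supported continuous functions.

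Suppose that $w$ is supported in $\mathcal O$. Then $w(X/T) = w_0(x/T, u(X), T^{-2}A_0[X])$ with $w_0$ continuous and compactly supported. When $f(A_0[X]) \ne 0$, the last argument may be replaced by $0$ with a uniform error $o(1)$. We conclude that
\[ T^{D-N}\cN_T(0) = T^{D-N} \int w(X/T)f(A_0[X]) \dd X + o(1) = \sigma_w(0)\int_{\cS} f + o(1). \]
For general $w$, we use a partition of unity. A piece supported away from $\{A_0[X] = 0\}$ contributes nothing for large $T$. By Witt's theorem, every $X$ of rank $k$ with $A_0[X] = 0$ is moved into $\mathcal O$ by an isometry $g$ of $A_0$. For a piece supported near such an $X$, we apply the above argument to $g\Lambda$. \qed

\section{Counting frames and simplices}
\label{s7}

We now prove the corollary. Let $A$ be irrational and $w \ge 0$. Since $\sigma_w$ is bounded and $\mathcal J$ is Jordan measurable, we may squeeze the indicator function of $\mathcal J$ between smooth functions in Theorem \ref{thm1}. This gives, uniformly in $B$,
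\begin{equation}\label{eq7.1}
\sum_{A[X] \in B + \mathcal J} w(X/T) = T^{N-D} \big( \sigma_w(T^{-2}B)\vol(\mathcal J) + o(1) \big).
\end{equation}

For (i), let $\rho > 1$, and choose $0 \le w_\rho \le 1$ equal to $1$ for $|X| \le 1$ and to $0$ for $|X| \ge \rho$. The indicator function of the unit ball lies between $w_\rho(\rho X)$ and $w_\rho(X)$. By homogeneity, the corresponding densities at $0$ are $\rho^{D-N}\sigma_{w_\rho}(0)$ and $\sigma_{w_\rho}(0)$. Letting $\rho \to 1$ in \eqref{eq7.1}, we obtain (i) with $c_{A,k} = \lim_{\rho \to 1} \sigma_{w_\rho}(0)$. As $p,q \ge k$, there is a matrix $X_0$ of rank $k$ with $|X_0| < 1$ and $A[X_0] = 0$. The map $X \mapsto A[X]$ is a submersion at $X_0$, so $c_{A,k} > 0$.

For (ii), take $w = 1$ on all $X$ for which $A[X]$ lies in a fixed compact neighborhood of $\mathcal K$. For large $T$, the left side of \eqref{eq7.1} is then the number we want. For $Y \in \mathcal K$, Wishart's formula gives
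\[ \sigma_w(Y) = \pi^{N/2}\,\Gamma_k(n/2)^{-1}(\det A)^{-k/2}(\det Y)^{(n-k-1)/2}, \]
and (ii) follows.

For (iii), the hypothesis gives $H_A(T) \gtrsim T^\tau$, where $\tau = \min(1, 2/(\mu+1))$. By compactness, there is a $w \ge 0$, supported on matrices of rank $k$, with $\sigma_w \gtrsim 1$ on $\mathcal K$. Let $f(Y) = f_0(T^\eta Y)$, where $f_0 \ge 0$ is a fixed nonzero smooth function supported in $|Y| < 1$. Then $\|f\|_* \lesssim T^{(3D+2)\eta}\int f$. If $(3D+2)\eta < \delta\tau$, Theorem \ref{thm1} shows that $\cN_T(B) > 0$ for all large $T$ and all $B \in T^2\mathcal K$. \qed

\section{Final remarks}
\label{s8}

The counterexamples in Section \ref{s6} use rational isotropic subspaces, so they say nothing about definite forms. We do not know the least $n$ for which part (ii) of the corollary holds. Our proof needs $2\beta < 1$ in \eqref{eq3.3}, and going further would presumably require cancellation in the integral \eqref{eq3.1}. Similarly, in signature $(k+2,k)$ we have obtained no error term, and we have treated only weights supported on matrices of rank $k$.

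Part (ii) of the corollary, like Raghavan's theorem, assumes that the eigenvalues of $B$ are comparable. By analogy with \cite{HKK}, one may ask whether $n \ge 2k+3$ suffices for the approximate representation of all reduced $B$ with large minimum. This would require a version of Proposition \ref{p1} in which the columns of $X$ have unrelated sizes, and our argument does not provide one.

\begin{thebibliography}{99}

\bibitem{BQ12} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. \textbf{187} (2012), 37--59.

\bibitem{BG99} V. Bentkus and F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. (2) \textbf{150} (1999), 977--1027.

\bibitem{BP92} A. Borel and G. Prasad, \emph{Values of isotropic quadratic forms at $S$-integral points}, Compositio Math. \textbf{83} (1992), 347--372.

\bibitem{BGHM} P. Buterus, F. G\"otze, T. Hille, and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022), 857--961.

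\bibitem{DM89} S. G. Dani and G. A. Margulis, \emph{Values of quadratic forms at primitive integral points}, Invent. Math. \textbf{98} (1989), 405--424.

\bibitem{DL72} H. Davenport and D. J. Lewis, \emph{Gaps between values of positive definite quadratic forms}, Acta Arith. \textbf{22} (1972), 87--105.

\bibitem{EM04} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, Random Walks and Geometry, de Gruyter, 2004, pp. 431--444.

\bibitem{EMM} A. Eskin, G. Margulis, and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) \textbf{147} (1998), 93--141.

\bibitem{GGN} A. Ghosh, A. Gorodnik, and A. Nevo, \emph{Optimal density for values of generic polynomial maps}, Amer. J. Math. \textbf{142} (2020), 1945--1979.

\bibitem{GW07} A. Gorodnik and B. Weiss, \emph{Distribution of lattice orbits on homogeneous varieties}, Geom. Funct. Anal. \textbf{17} (2007), 58--115.

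\bibitem{Go04} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

\bibitem{HKK} J. S. Hsia, Y. Kitaoka, and M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. \textbf{301} (1978), 132--141.

\bibitem{KY26} W. Kim and K. Yeon, \emph{On systems of quadratic forms in many variables}, preprint (2026), arXiv:2611.40098.

\bibitem{Mar87} G. A. Margulis, \emph{Formes quadratiques ind\'efinies et flots unipotents sur les espaces homog\`enes}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{304} (1987), 249--253.

\bibitem{Mu08} W. M\"uller, \emph{Systems of quadratic Diophantine inequalities and the value distribution of quadratic forms}, Monatsh. Math. \textbf{153} (2008), 233--250.

\bibitem{Ra59} S. Raghavan, \emph{Modular forms of degree $n$ and representation by quadratic forms}, Ann. of Math. (2) \textbf{70} (1959), 446--477.

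\bibitem{Ra91} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem{Ro55} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955), 249--287.

\bibitem{Sh96} N. A. Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. \textbf{106} (1996), 105--125.

\bibitem{SS00} R. Sturman and J. Stark, \emph{Semi-uniform ergodic theorems and applications to forced systems}, Nonlinearity \textbf{13} (2000), 113--143.

\end{thebibliography}

\end{document}
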